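\documentclass[oneside,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\db}{\overline{\partial}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bC}{\mathbb{C}}

\begin{document}
\title{Uniqueness of Static Tangent Flows of K\"ahler Metric Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an $\bF$-limit of noncollapsed K\"ahler-Ricci flows has a unique tangent flow at every point whose tangent flows are Ricci-flat cones. We assume no polarization, no curvature bound, and no regularity of the cone links. This follows from a uniform statement about smooth flows: if a K\"ahler-Ricci flow is close to some Ricci-flat cone at each scale of an arbitrarily long interval, then a single cone works at all of these scales. In particular, the uniqueness theorem of Donaldson and Sun holds for non-polarized limits of K\"ahler-Einstein manifolds. The proof replaces holomorphic functions by solutions of the heat equation, corrected at each scale so that their failure to be holomorphic is summable.
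\end{abstract}
\maketitle

\section{Introduction}

Let $(M_i^{2n},g_i,p_i)$ be closed, pointed K\"ahler-Einstein manifolds with
\begin{align}
Rc(g_i)&=\mu_i g_i,\qquad |\mu_i|\leq 1,\label{einstein}\\
\mathrm{Vol}(B(p_i,1))&\geq v>0,\label{volume}
\end{align}
and let $(X,d,p)$ be a pointed Gromov-Hausdorff limit. Every tangent cone of $X$ is a metric cone \cite{CC} which is homeomorphic to a normal affine variety \cite{LS}. A basic question is whether this cone depends on the sequence of scales used to define it. Under a lower Ricci bound alone, it can \cite{CN}. For Einstein metrics it does not, provided one tangent cone has a smooth link \cite{CM}. For singular links, the main result is that of Donaldson and Sun \cite{DS}, who proved uniqueness when the $M_i$ are \emph{polarized}, meaning that their K\"ahler forms are curvature forms of line bundles. The polarization lets them solve the $\db$-equation, and their argument rests on the resulting ring of holomorphic functions.

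The goal of this paper is to prove uniqueness for K\"ahler-Ricci flows, with no polarization. Let $(M_i^{2n},(g_{i,t})_{t\in(-T_i,0]})$ be closed K\"ahler-Ricci flows with $T_i\to T_\infty\in(0,\infty]$, and let $x_i\in M_i$ be points whose Nash entropy at a fixed scale is bounded below. By Bamler's theory \cite{Bam1,Bam2,Bam3}, a subsequence satisfies
\begin{equation}\label{Flimit}
(M_i,(g_{i,t}),(\nu_{x_i,0;t}))\xrightarrow[i\to\infty]{\bF}(\cX,(\nu_{x_\infty;t})),
\end{equation}
and each tangent flow of $\cX$ is a singular shrinking soliton. We call $\cX$ a \emph{K\"ahler metric flow}. Hallgren and Jian \cite{HJ} constructed isometric actions on its tangent flows. Hallgren \cite{Hal} showed that the Ricci-flat ones are affine varieties, and Hallgren and Zhang \cite{HZ} showed that all of them are quasi-projective and log terminal.

Sun and Zhang \cite{SZ} formulated conjectures which would imply that these tangent flows are unique. Uniqueness is known for the flow on a Fano manifold in its anticanonical class \cite{CSW}, at cylindrical singularities \cite{FL}, and for tangent cones of a singular K\"ahler-Ricci shrinker \cite{HZ}. In the first and last of these cases, the metric is polarized by the anticanonical bundle. A general K\"ahler metric flow has no such structure, and its time slices are not known to carry any nonconstant holomorphic function near a singular point.

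We say $y\in\cX$ is a \emph{static point} if every tangent flow at $y$ is Ricci-flat on its regular part. Each such tangent flow is the static flow on a Ricci-flat K\"ahler cone, whose link may be singular.

\begin{thm}\label{main1}
Let $\cX$ be a K\"ahler metric flow and let $y\in\cX$ be a static point. Then any two tangent flows at $y$ are isometric, by an isometry which is holomorphic on the regular part.

The same holds for the tangent flows at infinity, if $T_\infty=\infty$, $\inf_{\tau>0}\cN_{x_\infty}(\tau)>-\infty$, and all tangent flows at infinity are Ricci-flat.
\end{thm}

The proof takes place on the smooth flows, and gives a statement which is uniform in the number of scales. We use the notions of almost-selfsimilar and almost-static points from \cite[Section 5]{Bam3}.

\begin{thm}\label{main2}
For any $\epsilon>0$ and $Y<\infty$, the following holds if $\delta\leq\overline{\delta}(n,\epsilon,Y)$. Let $(M^{2n},(g_t)_{t\in I})$ be a closed K\"ahler-Ricci flow, let $0<r_1\leq r_2$, and suppose $\cN_{x_0,t_0}(r_2^2)\geq-Y$. Assume $(x_0,t_0)$ is $(\delta,r)$-selfsimilar and $(\delta,r)$-static for every $r\in[r_1,r_2]$. Then there is a single Ricci-flat K\"ahler cone $Z$ such that, for every $r\in[r_1,r_2]$, the metric flow pair
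\[
\left(M,(r^{-2}g_{t_0+r^2t})_{t\in[-\epsilon^{-1},0]},(\nu_{x_0,t_0;t_0+r^2t})_{t\in[-\epsilon^{-1},0]}\right)
\]
has $\bF$-distance less than $\epsilon$ from the static flow on $Z$, based at its vertex.
\end{thm}

The point is that $\delta$ does not depend on $r_2/r_1$. For polarized K\"ahler-Einstein manifolds, long intervals of scales were studied in \cite{Sun}. In the following two situations, the hypothesis of Theorem \ref{main1} is automatic.

\begin{cor}\label{maincor}
$(i)$ Suppose that in \eqref{Flimit}, the scalar curvatures are uniformly bounded above on each compact subinterval of $(-T_\infty,0)$. Then every point of $\cX_{<0}$ has a unique tangent flow.

$(ii)$ Every pointed Gromov-Hausdorff limit of closed K\"ahler-Einstein manifolds satisfying \eqref{einstein} and \eqref{volume} has a unique tangent cone at each point.
\end{cor}

By the Type I scalar curvature bound of Jian and Song \cite{JS1}, part $(i)$ applies to every blow-up limit of a finite-time singularity of a closed K\"ahler-Ricci flow, with arbitrary basepoints and scales. Part $(ii)$ removes the polarization from the uniqueness theorem of \cite{DS}.

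We do not treat points having a tangent flow which is not Ricci-flat; see \cite[Conjecture 1.3]{JS2} for this problem at a finite-time singularity. Such a soliton may contain compact curves, so it is not determined by its holomorphic functions. One would have to use sections of $K^{-m}$, and for these the analogue of Lemma \ref{heat} contains an uncontrolled Ricci term.

To explain the proof, we first describe the argument of \cite{DS}. There one has a fixed graded ring, built from holomorphic functions, and each scale gives an inner product on it. In orthonormal bases, the structure constants of the ring trace out a path in a single orbit of a reductive group $G$. The tangent cones are limit points of this path, and the local structure of the $G$-action near a point with reductive stabilizer forces them to coincide. Our starting observation is that the path need not lie in one orbit. It suffices that its total drift across orbits be small. We arrange this as follows.
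\begin{itemize}
\item If $u$ solves the heat equation along a K\"ahler-Ricci flow, then $|\db u|$ is a subsolution, whatever the curvature. Near a Ricci-flat cone, this lets us shrink $\db u$ by any prescribed factor, using a correction comparable in size to $\db u$. The $\db$-equation is only ever solved on the cone.
\item We use these corrections to show that the degrees of holomorphic functions are the same for all cones seen along an interval of scales.
\item We transport a finite family of almost-holomorphic functions from each scale to the next. Both its failure to be holomorphic and its failure to be closed under multiplication decay geometrically.
\item The approximate structure constants then move along $G$-orbits up to summable errors, so locally defined invariants of the $G$-action are almost constant. We conclude as in \cite{DS}.
\end{itemize}
The use of the heat flow of $(0,1)$-forms to study cones in this setting is due to Hallgren \cite{Hal}.

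In Section 2, we collect the facts we need about limit cones and the heat equation. In Section 3, we study almost-holomorphic functions on flows converging to a cone. In Section 4, we show that the holomorphic spectrum is constant along an interval of scales. In Section 5, we construct the frames and estimate their errors. In Section 6, we prove Theorems \ref{main1} and \ref{main2} and Corollary \ref{maincor}.

\section{Preliminaries and Notation}

Throughout, $n$ is the complex dimension, $\partial_tg_t=-2Rc(g_t)$, and $\square=\partial_t-\Delta$. For metric flows, $\bF$-convergence and the Nash entropy, we refer to \cite{Bam1,Bam2,Bam3} and to the summary in \cite[Section 2]{HJ}.

A \emph{pointed flow} is a closed K\"ahler-Ricci flow $(M,(g_t)_{t\in[-T,0]})$ with a point $x\in M$. We write $\nu_t:=\nu_{x,0;t}$ for its conjugate heat kernel measures and $\|\cdot\|_{p,t}$ for the norm of $L^p(\nu_t)$. Functions are complex-valued. Forms are measured with the Hermitian extension of $g_t$, so that $|du|^2=|\partial u|^2+|\db u|^2$. For $s\leq t$, we let $P_{s,t}u$ be the value at time $t$ of the solution of the heat equation which equals $u$ at time $s$.

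\begin{lem}\label{heat}
Let $u,v$ solve the heat equation on a pointed flow for times in $[s,t]$, where $t<0$. Let $\phi$ be any of $|u|$, $|du|$, $|\db u|$. Then:

$(i)$ $\|\phi\|_{p,t}\leq\|\phi\|_{p,s}$ for all $p\geq1$,

$(ii)$ $\|\phi\|_{p,t}\leq\|\phi\|_{2,s}$ if $p\geq2$ and $s\leq(p-1)t$,

$(iii)$ $2(t-s)\|du\|_{2,t}^2\leq\|u\|_{2,s}^2$,

$(iv)$ $\|u_tv_t-P_{s,t}(u_sv_s)\|_{2,t}\leq2(t-s)\left(\|du\|_{4,s}\|\db v\|_{4,s}+\|\db u\|_{4,s}\|dv\|_{4,s}\right)$.
\end{lem}

\begin{proof}
The form $\alpha=du$ solves
\begin{equation}\label{formheat}
\partial_t\alpha=\Delta\alpha-Rc(\alpha).
\end{equation}
Both terms on the right preserve type, so $\alpha=\db u$ also solves \eqref{formheat}. In either case $\square|\alpha|^2=-2|\nabla\alpha|^2$. Also $\square|u|^2=-2|du|^2$. Thus $\square\sqrt{\phi^2+\epsilon}\leq0$ for every $\epsilon>0$. This gives $(i)$, and $(ii)$ is the hypercontractivity of the heat kernel \cite[Theorem 12.1]{Bam1}. For $(iii)$, integrate $\square|u|^2=-2|du|^2$ against $\nu$ and use $(i)$.

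The complex bilinear extension of $g$ vanishes on two $1$-forms of the same type, so
\[
|\square(uv)|=2|g(du,dv)|\leq2\left(|du||\db v|+|\db u||dv|\right).
\]
Now $(iv)$ follows from Duhamel's formula, H\"older's inequality and $(i)$.
\end{proof}

We next describe the limits that we will encounter.

\begin{thm}[c.f. Theorems 2.16, 2.18, 15.69, 15.80 in \cite{Bam3}, and Section 2 of \cite{HJ}]\label{limits}
Let $(M_i,(g_{i,t})_{t\in[-T_i,0]},x_i)$ be pointed flows with $T_i\to\infty$ and $\cN_{x_i,0}(1)\geq-Y$, which $\bF$-converge on compact time intervals. Suppose the limit is a metric soliton whose regular part is Ricci-flat. This is the case if $(x_i,0)$ is $(\delta_i,1)$-selfsimilar and $(\delta_i,1)$-static with $\delta_i\to0$. Then the limit is the static flow on a proper metric cone $Z$ with vertex $o$, and after passing to a subsequence the following hold, where $r:=d(o,\cdot)$.

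$(i)$ $Z$ is the completion of its regular part $(\cR,g,J)$. This is an open subset and a Ricci-flat K\"ahler manifold, on which $\nabla^2r^2=2g$.

$(ii)$ The reference measures satisfy $\nu_t(\cR)=1$ and $d\nu_t=(4\pi|t|)^{-n}e^{-W-r^2/4|t|}dg$, where $W\in[-Y,0]$.

$(iii)$ For every $p<4$, the $\rho$-neighborhood of $Z\setminus\cR$ meets any bounded set in volume $O(\rho^p)$.

$(iv)$ There are time-preserving open embeddings $\psi_i$ of an exhaustion of $\cR\times(-\infty,0)$ into $M_i\times[-T_i,0]$. Under $\psi_i$, the metrics, the complex structures, the vector fields $\partial_t$ and the densities of $\nu_t$ converge smoothly on compact sets.

$(v)$ The limit flow is determined by $(\cR,g)$ and $r$, and it is isometric to each of its parabolic rescalings.
\end{thm}

In this situation we say that the pointed flows \emph{converge to} $Z$. We let $\fZ(n,Y)$ be the set of K\"ahler cones which arise in this way.

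For $Z\in\fZ(n,Y)$, let $\cA_\lambda=\cA_\lambda(Z)$ be the space of holomorphic functions on $\cR$ which are homogeneous of degree $\lambda$ under dilations, and set $\cA(Z):=\bigoplus_\lambda\cA_\lambda$. Let $\cH_t$ be the space of holomorphic functions on $\cR$ lying in $L^2(\nu_t)$. The next theorem contains all the algebraic geometry that we use.

\begin{thm}\label{algebra}
Let $Z\in\fZ(n,Y)$.

$(i)$ $\cA(Z)$ is a finitely generated domain, with $\cA_0=\bC$ and $\cA_\lambda=0$ for $\lambda<0$. The cone $Z$ is identified with the normal affine variety $\mathrm{Spec}\,\cA(Z)$, and $\cR$ with its smooth locus. For each $t<0$, the space $\cH_t$ is the orthogonal Hilbert sum of the $\cA_\lambda$, and
\begin{equation}\label{homogeneous}
\|h\|_{2,t}=|t|^{\lambda/2}\|h\|_{2,-1}\qquad\text{for }h\in\cA_\lambda.
\end{equation}

$(ii)$ The group of graded automorphisms of $\cA(Z)$ is reductive.

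$(iii)$ If $Z'\in\fZ(n,Y)$ and $\cA(Z')\cong\cA(Z)$ as graded algebras, then there is a holomorphic isometry $Z'\to Z$ preserving the vertices.

$(iv)$ Only finitely many Hilbert functions $\lambda\mapsto\dim\cA_\lambda(Z)$ occur in $\fZ(n,Y)$. There is $\Lambda=\Lambda(n,Y)$ such that every $\cA(Z)$ has a presentation with generators and relations of degree at most $\Lambda$.
\end{thm}

\begin{proof}
By \cite[Theorem 1.1 and the remarks following it]{Hal}, $Z$ is a normal affine variety with smooth locus $\cR$. It has an embedding in $\bC^N$ which is equivariant for the compact torus generated by the Reeb field $\xi=J(r\partial_r)$. This torus preserves $\nu_t$, and a holomorphic function is homogeneous of degree $\lambda$ exactly when $\xi h=\sqrt{-1}\lambda h$. Fourier decomposition then gives $(i)$.

By \cite[Theorem B]{HZ}, $Z$ is log terminal and its metric has locally bounded potentials. So $(Z,\xi)$ is a Fano cone carrying a weak Ricci-flat K\"ahler cone metric. For such cones, the group of automorphisms preserving $\xi$ is reductive, and the metric is unique up to this group; see \cite[Appendix]{DS}, and also \cite{LWX,Li}. This gives $(ii)$ and $(iii)$.

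Such a cone is K-semistable, and its normalized volume is $n^n$ times its volume density \cite{CS,HS,LX}. Here the density is $e^W\geq e^{-Y}$. By \cite{XZ}, the $n$-dimensional K-semistable Fano cones with normalized volume bounded below are fibers of finitely many flat families of finite type, each with a fiberwise torus action. On a K-semistable fiber, $\xi$ is the unique normalized minimizer of the volume, so it is constant on each connected family. This gives the first claim of $(iv)$. The second follows by restricting equivariant presentations of the families to their fibers.
\end{proof}

Finally, suppose pointed flows converge to $Z$, and fix $t<0$. Let $u_i$ be functions or forms on $M_i$ with $\|u_i\|_{2,t}$ bounded. We say $u_i\to u$ \emph{weakly at time $t$} if $\psi_{i,t}^{\ast}u_i\to u$ weakly in $L^2_{loc}(\cR)$, and \emph{strongly} if in addition $\|u_i\|_{2,t}\to\|u\|_{2,t}$. Since $\nu_t(\cR)=1$, the usual properties hold:
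\begin{itemize}
\item Bounded sequences have weakly convergent subsequences, and the norm is lower semicontinuous.
\item The inner product of a strongly and a weakly convergent sequence converges.
\item If $\psi_{i,t}^{\ast}u_i\to u$ in $L^2_{loc}(\cR)$ and $\|u_i\|_{p,t}$ is bounded for some $p>2$, then $u_i\to u$ strongly.
\end{itemize}
For $w\in C_c^\infty(\cR)$, its \emph{transplant} at time $t$ is $w\circ\psi_{i,t}^{-1}$, extended by zero.

\section{Almost-Holomorphic Functions near a Ricci-Flat Cone}

In this section, we fix pointed flows $(M_i,(g_{i,t}),x_i)$ converging to $Z\in\fZ(n,Y)$. We first show that the singular set of $Z$ is negligible for the $\db$-operator on functions. Related removability statements, proved using refined Kato inequalities, appear in \cite{HZ}.

\begin{lem}\label{density}
Suppose $w\in C^\infty(\cR)$ and $w,\db w\in L^2(\nu_t)$. Then there are $w_l\in C_c^\infty(\cR)$ with $w_l\to w$ and $\db w_l\to\db w$ in $L^2(\nu_t)$.
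\end{lem}

\begin{proof}
After multiplying by a radial cutoff with small gradient, we can assume $w$ has bounded support, and then replace $\nu_t$ by $dg$. By Theorem \ref{limits}$(iii)$, there are Lipschitz functions $\chi_\rho:Z\to[0,1]$ which vanish near $Z\setminus\cR$, converge to $1$ on $\cR$ as $\rho\to0$, and satisfy $\int_{\mathrm{supp}(w)}|d\chi_\rho|^3dg\to0$.

For $k>0$, define $F_k:\bC\to\bC$ by $F_k(z):=sz$, where $s:=(1+|z|^2/k^2)^{-1/3}$. The differential of $F_k$ has norm $s\leq1$, and its Jacobian determinant satisfies $s^2/3\leq\mathcal{J}\leq1$. Set $v:=F_k(w)$. Then $|v|\leq k^{2/3}|w|^{1/3}$, so $v\in L^6$. Since $dv\wedge d\overline{v}=\mathcal{J}\,dw\wedge d\overline{w}$, we have
\[
|\partial v|^2-|\db v|^2=\mathcal{J}\left(|\partial w|^2-|\db w|^2\right).
\]
It follows that
\[
|dv|^2\leq3\mathcal{J}|dw|^2\leq3\left(|\partial v|^2-|\db v|^2\right)+6|\db w|^2.
\]
The measure $(|\partial v|^2-|\db v|^2)dg$ is a constant multiple of $d(v\,d\overline{v}\wedge\omega^{n-1})$. Stokes' theorem therefore gives
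\[
\int\chi_\rho^2|dv|^2\leq C\int\chi_\rho|v||d\chi_\rho||dv|+6\int|\db w|^2,
\]
where $C=C(n)$. By Cauchy's inequality,
\[
\int\chi_\rho^2|dv|^2\leq C\int|d\chi_\rho|^2|v|^2+C\int|\db w|^2.
\]
The first integral on the right tends to zero as $\rho\to0$, by H\"older's inequality and $v\in L^6$. Hence $\int|dv|^2\leq C\int|\db w|^2$, and $\chi_\rho v\to v$ in $W^{1,2}$. Letting $k\to\infty$, Fatou's lemma gives $dw\in L^2$, and then $F_k(w)\to w$ in $W^{1,2}$ by dominated convergence. Each $\chi_\rho F_k(w)$ is Lipschitz with compact support in $\cR$, so mollification completes the proof.
\end{proof}

\begin{lem}\label{hormander}
Let $\alpha$ be a smooth, $\db$-closed $(0,1)$-form on $\cR$ with $\|\alpha\|_{2,-1/4}\leq1$. For any $\kappa>0$, there exists $w\in C_c^\infty(\cR)$ with $\|w\|_{2,-1/4}<1$ and $\|\alpha-\db w\|_{2,-1/4}<\kappa$.
\end{lem}

\begin{proof}
We use Demailly's form of H\"ormander's theorem \cite[Th\'eor\`eme 4.1]{Dem}. It applies to a possibly incomplete K\"ahler manifold $(\cR,\omega)$ which admits some complete K\"ahler metric, and a Hermitian line bundle $L$ with curvature at least $c\omega$, where $c>0$. It states that each $\db$-closed $L$-valued $(n,1)$-form $\alpha\in L^2$ equals $\db w$ for some $w$ with $\|w\|^2\leq c^{-1}\|\alpha\|^2$.

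By Theorem \ref{algebra}$(i)$, $\cR$ is a smooth quasi-projective variety, so it admits a complete K\"ahler metric. Take $L=K_{\cR}^{-1}$ with the metric defined by the volume form $\nu_{-1/4}$. Its curvature is $\sqrt{-1}\partial\db r^2=2\omega$. We obtain a solution of $\db w=\alpha$ with $\|w\|_{2,-1/4}^2\leq\frac12$. It is smooth by ellipticity, so we can apply Lemma \ref{density}.
\end{proof}

The next lemma identifies $\cH_s$ with the set of limits of almost-holomorphic functions, and shows that the heat flow acts trivially on these limits.

\begin{lem}\label{hololimit}
Let $s<t<0$.

$(i)$ Suppose $v_i\in C^\infty(M_i)$, $v_i\to h$ weakly at time $s$, and $\|\db v_i\|_{2,s}\to0$. Then $h\in\cH_s$, and $P_{s,t}v_i\to h$ strongly at time $t$.

$(ii)$ For any $h\in\cH_s$, there are $v_i\in C^\infty(M_i)$ with $v_i\to h$ strongly at time $s$ and $\|\db v_i\|_{2,s}\to0$.
\end{lem}

\begin{proof}
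$(i)$ The limit satisfies $\db h=0$ as a distribution, so $h\in\cH_s$. Extend $v_i$ by the heat equation. By Lemma \ref{heat}$(i)$, $\|v_i\|_{2,t'}$ is bounded and $\|\db v_i\|_{2,t'}\to0$, uniformly for $t'\in[s,t]$.

Let $\phi\in C_c^\infty(\cR)$, and let $\phi_i$ be its transplant at each time. Since $\Delta=-2\db^{\ast}\db$ on functions,
\[
\left|\frac{d}{dt'}\int_{M_i}v_i\phi_i\,dg_{i,t'}\right|\leq2\int_{M_i}|\db v_i||d\phi_i|\,dg_{i,t'}+\int_{M_i}|v_i|\left|\partial_t\phi_i-R_{g_i}\phi_i\right|dg_{i,t'}.
\]
By Theorem \ref{limits}$(iv)$, $\partial_t\phi_i$ and $R_{g_i}\phi_i$ tend to zero uniformly, and the density of $\nu_{t'}$ is bounded below on the support of $\phi_i$. So the right side tends to zero uniformly, and $P_{s,t}v_i\to h$ weakly at time $t$. Interior parabolic estimates show that the convergence is smooth on compact subsets of $\cR$. Lemma \ref{heat}$(ii)$ gives a bound in $L^p(\nu_t)$ for some $p>2$, so the convergence is strong.

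$(ii)$ Transplant the approximations of $h$ given by Lemma \ref{density}, and use a diagonal argument.
\end{proof}

From now on, we abbreviate
\[
P':=P_{-1,-1/4},\qquad P'':=P_{-1/4,-1/16},\qquad P:=P''P'.
\]
The following correction lemma is our substitute for solving the $\db$-equation on $M_i$. It places no bound on the functions $v_i$ themselves.

\begin{lem}\label{correction}
Suppose $v_i\in C^\infty(M_i)$ and $\|\db v_i\|_{2,-1}\leq1$, and let $\kappa>0$. After passing to a subsequence, there are $w_i\in C^\infty(M_i)$ such that
\[
\|w_i\|_{2,-1/4}\leq1,\qquad\sup_i\|w_i\|_{4,-1/4}<\infty,\qquad\|\db(P'v_i-w_i)\|_{2,-1/4}\leq\kappa.
\]
\end{lem}

\begin{proof}
The forms $\alpha_{i,t}:=\db P_{-1,t}v_i$ solve \eqref{formheat} and satisfy $\|\alpha_{i,t}\|_{2,t}\leq1$. By interior estimates, a subsequence converges smoothly on compact subsets of $\cR\times(-1,0)$. Let $\alpha$ be the limit at time $-1/4$. It is a $\db$-closed $(0,1)$-form with $\|\alpha\|_{2,-1/4}\leq1$. Lemma \ref{heat}$(ii)$ gives $\|\alpha_{i,-1/4}\|_{4,-1/4}\leq1$, so $\alpha_{i,-1/4}\to\alpha$ strongly. Let $w_i$ be the transplants of the function $w$ from Lemma \ref{hormander}, and discard finitely many $i$.
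\end{proof}

\section{Constancy of the Holomorphic Spectrum}

In this section, we begin the study of long intervals of scales. We first fix the setting for the rest of the paper.

\begin{defn}\label{chain}
Let $(M_i,(g_{i,t})_{t\in[-T_i,0]},x_i)$ be pointed flows with $T_i\to\infty$ and $\cN_{x_i,0}(1)\geq-Y$, and let $N_i\geq0$ be integers. For $0\leq j\leq N_i$, we write $(i,j)$ for the rescaled pointed flow $(M_i,(16^jg_{i,16^{-j}t}),x_i)$. These data form a \emph{static chain} if every sequence $(i_l,j_l)$ with $i_l\to\infty$ has a subsequence converging to a cone in $\fZ(n,Y)$.

A convergent sequence $(i_l,j_l)$ with $i_l\to\infty$ is a \emph{test sequence}, and its limit is a \emph{limit cone} of the chain.
\end{defn}

Fix a static chain. Norms and heat operators always refer to the rescaled flow $(i,j)$ under consideration. A statement holds \emph{for large $i$} if there is an $i_0$ such that it holds for all $i\geq i_0$ and all $0\leq j\leq N_i$. Likewise, $o(1)$ denotes a quantity tending to zero as $i\to\infty$, uniformly in $j$. Constants never depend on $i$ or $j$. To prove a statement for large $i$, it suffices to check it along test sequences.

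Time $-1/16$ of $(i,j)$ is time $-1$ of $(i,j+1)$. Under this identification, $L^p$ norms of functions are unchanged, and norms of $1$-forms are multiplied by $1/4$. If $(i_l,j_l)$ converges to $Z$, then so does $(i_l,j_l+1)$, because dilations of $Z$ are holomorphic.

\begin{lem}\label{uniform}
For any $\kappa>0$, there exists $A<\infty$ such that the following holds for large $i$. If $v\in C^\infty(M_i)$ and $\|\db v\|_{2,-1}\leq\epsilon$, then there is $w\in C^\infty(M_i)$ with
\[
\|w\|_{2,-1/4}\leq\epsilon,\qquad\|w\|_{4,-1/4}\leq A\epsilon,\qquad\|\db(P'v-w)\|_{2,-1/4}\leq\kappa\epsilon.
\]
\end{lem}

\begin{proof}
If $\epsilon=0$, take $w=0$. Otherwise we can scale so that $\epsilon=1$. If the lemma fails, there is a test sequence with functions $v_l$ for which it fails with constants $A_l\to\infty$. This contradicts Lemma \ref{correction}.
\end{proof}

For a cone $Z$, let $h_1,h_2,\dots$ be an orthogonal homogeneous basis of $\cA(Z)$, ordered by degree. Let $\lambda_k(Z)$ be the degree of $h_k$.

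\begin{prop}\label{spectrum}
After passing to a subsequence in $i$, all limit cones of the chain have the same Hilbert function.
\end{prop}

\begin{proof}
By Theorem \ref{algebra}$(iv)$, finitely many of the numbers $\lambda_k(Z)$ determine the Hilbert function of $Z\in\fZ(n,Y)$. So it suffices to make $\lambda_k$ constant for one fixed $k$. Given $\beta>0$, define
\[
\sigma(i,j):=\sup_V\ \inf_{v\in V\setminus\{0\}}\frac{\|Pv\|_{2,-1/16}}{\|P'v\|_{2,-1/4}}.
\]
The supremum is over $k$-dimensional subspaces $V\subseteq C^\infty(M_i)$ on which $P'$ is injective and
\begin{equation}\label{constraint}
\|\db v\|_{2,-1}\leq\beta\|P'v\|_{2,-1/4}.
\end{equation}
We set $\sigma(i,j):=0$ if there is no such subspace.

\smallskip\noindent\textbf{Claim:} Along a test sequence with limit $Z$,
\[
2^{-\lambda_k(Z)}\leq\liminf_{l\to\infty}\sigma(i_l,j_l)\leq\limsup_{l\to\infty}\sigma(i_l,j_l)\leq2^{-\lambda_k(Z)}+2\sqrt{k}\beta.
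\]

For the lower bound, apply Lemma \ref{hololimit}$(ii)$ to $h_1,\dots,h_k$ at time $-1$, and let $V_l$ be the span of the resulting functions. By Lemma \ref{hololimit}$(i)$, their Gram matrices at times $-1/4$ and $-1/16$ converge to those of $h_1,\dots,h_k$. So \eqref{constraint} holds for large $l$, and the bound follows from \eqref{homogeneous}.

For the upper bound, we may assume $\sigma(i_l,j_l)$ converges to a positive number. Choose $V_l$ within $1/l$ of the supremum, with a basis $v_l^1,\dots,v_l^k$ such that the functions $P'v_l^a$ are orthonormal. Applying Lemma \ref{uniform} with $\kappa=\kappa_l\to0$ slowly, we obtain $w_l^a$ with
\[
\|w_l^a\|_{2,-1/4}\leq\beta,\qquad\|\db(P'v_l^a-w_l^a)\|_{2,-1/4}\to0.
\]
Pass to a subsequence so that $P'v_l^a-w_l^a\to h^a\in\cH_{-1/4}$ weakly. Choose a unit vector $c\in\bC^k$ such that $h:=\sum_ac_ah^a$ is orthogonal to $h_1,\dots,h_{k-1}$, and set $v_l:=\sum_ac_av_l^a$. Then $\|P'v_l\|_{2,-1/4}=1$ and $\|h\|_{2,-1/4}\leq1+\sqrt{k}\beta$. Lemma \ref{hololimit}$(i)$, Lemma \ref{heat}$(i)$ and \eqref{homogeneous} give
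\[
\limsup_{l\to\infty}\|Pv_l\|_{2,-1/16}\leq\|h\|_{2,-1/16}+\sqrt{k}\beta\leq2^{-\lambda_k(Z)}(1+\sqrt{k}\beta)+\sqrt{k}\beta.
\]
The Claim follows. $\square$

\smallskip
The set $\{2^{-\lambda_k(Z)}:Z\in\fZ(n,Y)\}$ is finite. Choose $\beta$ so that its elements are more than $6\sqrt{k}\beta$ apart. For large $i$, the number $\sigma(i,j)$ is then within $3\sqrt{k}\beta$ of a unique element $\varsigma(i,j)$ of this set. Along a test sequence with limit $Z$, we eventually have $\varsigma(i_l,j_l)=2^{-\lambda_k(Z)}$.

Since $(i_l,j_l)$ and $(i_l,j_l+1)$ have the same limit, $\varsigma(i,j)=\varsigma(i,j+1)$ for large $i$ and all $j<N_i$. Thus $\varsigma(i,j)$ is independent of $j$, and we can pass to a subsequence along which it is independent of $i$.
\end{proof}

\section{Frames with Summable Errors}

In this section, we construct approximations to the ring $\cA(Z)$ at every scale of the chain, and we compare consecutive ones. We assume the conclusion of Proposition \ref{spectrum}.

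By a \emph{degree}, we mean a number $\lambda$ with $\cA_\lambda\neq0$ for the limit cones. Sums of degrees are degrees, since $\cA(Z)$ is a domain. Fix a degree $\Lambda$ for which Theorem \ref{algebra}$(iv)$ holds. Fix $\gamma>0$ such that each degree $\lambda\leq\Lambda$ has distance at least $\gamma$ from every other degree.

Let $E=\bigoplus_{\lambda\leq\Lambda}E_\lambda$ be an orthogonal sum of Hermitian vector spaces with $\dim E_\lambda=\dim\cA_\lambda$, and let $\mathrm{pr}_\lambda:E\to E_\lambda$ be the projections. Set
\[
k:=\dim E,\qquad E_{\leq\lambda}:=\bigoplus_{\mu\leq\lambda}E_\mu,\qquad d_\lambda:=\sum_{\mu\leq\lambda}\mu\dim E_\mu.
\]
The group $G:=\prod_\lambda GL(E_\lambda)$ acts on
\[
B:=\bigoplus_{\lambda+\mu\leq\Lambda}\mathrm{Hom}(E_\lambda\otimes E_\mu,E_{\lambda+\mu})
\]
by $(q\cdot b)(e,e'):=q\,b(q^{-1}e,q^{-1}e')$. The natural norm on $B$ is invariant under the subgroup $K:=\prod_\lambda U(E_\lambda)$.

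\begin{defn}
A \emph{frame} at $(i,j)$ is a linear map $U:E\to C^\infty(M_i)$ which is an isometric embedding into $L^2(\nu_{-1})$. Let $U^{\ast}$ be its adjoint, and let $\Pi_\lambda$ be the orthogonal projection onto $U(E_{\leq\lambda})$. We attach the following quantities to $U$.

$(i)$ $\ell(U):=\sup_{|e|=1}\left(\|Ue\|_{5,-1}+\|dUe\|_{4,-1}\right)$ and $\epsilon(U):=\sup_{|e|=1}\|\db Ue\|_{4,-1}$.

$(ii)$ $a(U):=\max_\lambda a_\lambda(U)$, where $16^{-d_\lambda-a_\lambda(U)}$ is the Gram determinant in $L^2(\nu_{-1/16})$ of the image under $PU$ of an orthonormal basis of $E_{\leq\lambda}$.

$(iii)$ $m(U):=\sup\|(1-\Pi_{\lambda+\mu})(Ue\cdot Ue')\|_{2,-1}$, where the supremum is over $\lambda+\mu\leq\Lambda$ and unit vectors $e\in E_\lambda$, $e'\in E_\mu$.

$(iv)$ $b(U)\in B$ is given by $b(U)(e,e'):=\mathrm{pr}_{\lambda+\mu}U^{\ast}(Ue\cdot Ue')$ for $e\in E_\lambda$, $e'\in E_\mu$.
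\end{defn}

Thus $\epsilon(U)$ measures the failure of $U$ to be holomorphic, and $m(U)$ measures its failure to be closed under multiplication. The number $a(U)$ will detect whether $U$ has the correct degrees.

A \emph{holomorphic frame} on a limit cone is an isometric embedding $U:E\to\cH_{-1}$ with values in $L^5(\nu_{-1})$. We define $a$, $m$ and $b$ for it by the same formulas, with $P$ the inclusion $\cH_{-1}\subseteq\cH_{-1/16}$. We say $U$ is \emph{graded} if $U(E_\lambda)=\cA_\lambda$ for all $\lambda\leq\Lambda$. In that case $a(U)=m(U)=0$, and $b(U)$ is the multiplication table of $\cA(Z)$ up to degree $\Lambda$.

\begin{lem}\label{framelimit}
Let $U_l$ be frames along a test sequence, with $\ell(U_l)$ bounded and $\epsilon(U_l)\to0$. Then a subsequence converges strongly at time $-1$ to a holomorphic frame $U_\infty$, and $a(U_l)$, $m(U_l)$, $b(U_l)$ converge to $a(U_\infty)$, $m(U_\infty)$, $b(U_\infty)$.
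\end{lem}

\begin{proof}
By Rellich's theorem, a subsequence converges in $L^4_{loc}(\cR)$. The $L^5$ bound then shows that the functions $U_le$ and their pairwise products converge strongly. This gives the convergence of $m$ and $b$. The rest follows from Lemma \ref{hololimit}$(i)$.
\end{proof}

For a holomorphic frame $U$, let $a_\lambda^+(U)$ be the value of $a_\lambda$ one scale later. That is, $16^{-d_\lambda-a_\lambda^+(U)}$ is the ratio of the Gram determinants of $U|_{E_{\leq\lambda}}$ at times $-1/256$ and $-1/16$.

\begin{lem}\label{alignment}
Let $U$ be a holomorphic frame. Then $0\leq a^+_\lambda(U)\leq a_\lambda(U)$, and the second inequality is strict if $0<a_\lambda(U)<\gamma$. If $a(U)=0$, then $U$ is graded.
\end{lem}

\begin{proof}
Let $e_1,\dots,e_p$ be an orthonormal basis of $E_{\leq\lambda}$. Decompose the unit vector $Ue_1\wedge\dots\wedge Ue_p\in\bigwedge^p\cH_{-1}$ according to total degree $d$. The smallest total degree is $d_\lambda$, and it occurs only on the line $\bigwedge^p(\bigoplus_{\mu\leq\lambda}\cA_\mu)$. All other total degrees are at least $d_\lambda+\gamma$.

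Let $X$ be the random variable which equals $16^{d_\lambda-d}$ with probability the squared norm of the component of degree $d$. It takes values in $\{1\}\cup(0,16^{-\gamma}]$. By \eqref{homogeneous},
\[
16^{-a_\lambda(U)}=\mathbb{E}X,\qquad16^{-a_\lambda^+(U)}=\frac{\mathbb{E}X^2}{\mathbb{E}X}.
\]
So $0\leq a_\lambda^+(U)\leq a_\lambda(U)$, and the second inequality is strict unless $X$ is constant. If $X$ is constant, then $a_\lambda(U)=0$ or $a_\lambda(U)\geq\gamma$.

If $a(U)=0$, then $U(E_{\leq\lambda})=\bigoplus_{\mu\leq\lambda}\cA_\mu$ for every $\lambda$. Taking orthogonal complements shows that $U$ is graded.
\end{proof}

We now construct the frames. Call $T\in GL(E)$ \emph{triangular} if it preserves each $E_{\leq\lambda}$ and its diagonal blocks $T_\lambda:=\mathrm{pr}_\lambda T|_{E_\lambda}$ are positive definite. If $Q$ is an injective linear map from $E$ to a Hilbert space, the Gram-Schmidt process gives a unique triangular $T$ such that $QT$ is isometric. This $T$ depends continuously on the Gram matrix of $Q$.

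\begin{prop}\label{frames}
After passing to a subsequence in $i$, there are frames $U_i^j$ at $(i,j)$ for $0\leq j\leq N_i$, numbers $\epsilon_i\to0$, and $C<\infty$ such that:

$(i)$ $\ell(U_i^j)\leq C$, $\epsilon(U_i^j)\leq2^{-j}\epsilon_i$, and $m(U_i^0)\to0$.

$(ii)$ Along any test sequence, a subsequence of the frames converges to a graded holomorphic frame.

$(iii)$ For $j<N_i$, there is a triangular $T_i^j$ such that for all unit vectors $e\in E$,
\[
\|U_i^{j+1}e-PU_i^jT_i^je\|_{4,-1/16}\leq C2^{-j}\epsilon_i.
\]
Moreover, $T_i^j=D+o(1)$, where $D$ acts on $E_\lambda$ as multiplication by $4^\lambda$.
\end{prop}

\begin{proof}
\textbf{Step 1: (The initial frame)} Pass to a subsequence so that $(i,0)$ converges to a cone, and choose a graded holomorphic frame on it. Apply Lemma \ref{hololimit}$(ii)$ at time $-16$ to the image of a basis of $E$. Then apply $P_{-16,-1}$ and orthonormalize. By Lemmas \ref{heat} and \ref{hololimit}, the resulting frames $U_i^0$ converge to the chosen frame, have $\ell(U_i^0)$ bounded, and satisfy $\epsilon_i:=\epsilon(U_i^0)\to0$. By Lemma \ref{framelimit}, $a(U_i^0)\to0$ and $m(U_i^0)\to0$.

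\smallskip\noindent\textbf{Step 2: (Passing to the next scale)} Set $c:=\frac12\cdot4^{-d_\Lambda-\gamma/2}$ and $\kappa:=c/k$, and let $A$ be given by Lemma \ref{uniform}. Let $i$ be large. Suppose $U$ is a frame at $(i,j)$ with $a(U)\leq\gamma/2$, such that $\epsilon:=\epsilon(U)$ satisfies $\sqrt{k}\epsilon\leq c$.

The Gram matrix of $PU$ has eigenvalues at most $1$ and determinant at least $4c^2$. Hence $\|PUe\|_{2,-1/16}\geq2c|e|$ for all $e\in E$. Apply Lemma \ref{uniform} to the image under $U$ of an orthonormal basis of $E$, and extend linearly. We obtain $w:E\to C^\infty(M_i)$ such that for unit vectors $e$,
\[
\|we\|_{2,-1/4}\leq\sqrt{k}\epsilon,\qquad\|we\|_{4,-1/4}\leq\sqrt{k}A\epsilon,\qquad\|\db(P'U-w)e\|_{2,-1/4}\leq\sqrt{k}\kappa\epsilon.
\]
Set $Q:=P''(P'U-w)$, so that $c|e|\leq\|Qe\|_{2,-1/16}\leq2|e|$. Let $T$ be the triangular map for which $U':=QT$ is isometric. Then $\|T\|\leq c^{-1}$, and $U'$ is a frame at $(i,j+1)$.

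By Lemma \ref{heat}$(ii)$ and the rescaling of $1$-forms,
\[
\epsilon(U')\leq\tfrac14c^{-1}\sqrt{k}\kappa\epsilon\leq\tfrac12\epsilon.
\]
Next, $\|(P'U-w)Te\|_{2,-1/4}\leq2c^{-1}$ for unit vectors $e$. Lemma \ref{heat}$(ii)$ then bounds $U'e$ in $L^5$. Using Lemma \ref{heat}$(iii)$ on $[-\frac14,-\frac3{16}]$ and Lemma \ref{heat}$(ii)$ on $[-\frac3{16},-\frac1{16}]$, we bound $dU'e$ in $L^4$. Thus $\ell(U')\leq C(c)$. Finally, $U'-PUT=-P''wT$, so
\[
\|U'e-PUTe\|_{4,-1/16}\leq c^{-1}\sqrt{k}A\epsilon.
\]
Starting from $U_i^0$, we define $U_i^{j+1}:=(U_i^j)'$ for as long as $j<N_i$ and $a(U_i^j)\leq\gamma/2$. The bounds in $(i)$ and the first bound in $(iii)$ hold for all frames so defined.

\smallskip\noindent\textbf{Step 3: (The degrees remain correct)} Fix $a_0\in(0,\gamma/2]$. We claim that for large $i$, all of these frames satisfy $a(U_i^j)\leq a_0$. In particular, the construction then continues until $j=N_i$.

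If not, then because $a(U_i^0)\to0$, there is a test sequence whose frames $U_l$ satisfy
\[
a(U_l)\leq a_0<a(U_l').
\]
By Lemma \ref{framelimit}, we can assume $U_l\to U_\infty$, where $a(U_\infty)\leq a_0$. The corresponding maps $Q_l$ converge strongly to $U_\infty$ at time $-1/16$, and $\|\db Q_le\|_{2,-1/16}\to0$. Since $U_l'(E_{\leq\lambda})=Q_l(E_{\leq\lambda})$, Lemma \ref{hololimit}$(i)$ on $[-\frac1{16},-\frac1{256}]$ gives $a_\lambda(U_l')\to a_\lambda^+(U_\infty)$. But Lemma \ref{alignment} gives $a_\lambda^+(U_\infty)<a_0$ for every $\lambda$, a contradiction.

Since $a_0$ was arbitrary, every limit frame has $a(U_\infty)=0$, and is therefore graded. This proves $(ii)$. By \eqref{homogeneous}, the Gram matrix of $Q_l$ converges to $D^{-2}$ along any test sequence. Hence $T_i^j=D+o(1)$.
\end{proof}

To estimate $m$, we need to know that an almost-holomorphic function which is orthogonal to the low-degree part of a frame decays quickly.

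\begin{lem}\label{decay}
There exists $C<\infty$ such that the following holds for large $i$. If $\sigma\leq\Lambda$ is a degree and $u\in C^\infty(M_i)$ is orthogonal to $U_i^j(E_{\leq\sigma})$ in $L^2(\nu_{-1})$, then
\[
\|Pu\|_{2,-1/16}\leq4^{-\sigma-\gamma/2}\|u\|_{2,-1}+C\|\db u\|_{2,-1}.
\]
\end{lem}

\begin{proof}
Otherwise, there is a test sequence with functions $u_l$ violating the inequality for a fixed $\sigma$ and constants $C_l\to\infty$. Normalize so that $\|u_l\|_{2,-1}=1$. Since $\|Pu_l\|_{2,-1/16}\leq1$, we have $\|\db u_l\|_{2,-1}\to0$. A subsequence converges weakly to some $h\in\cH_{-1}$ of norm at most $1$. By Proposition \ref{frames}$(ii)$, $h$ is orthogonal to $\cA_\lambda$ for all $\lambda\leq\sigma$. Lemma \ref{hololimit}$(i)$ and \eqref{homogeneous} now give
\[
4^{-\sigma-\gamma/2}\leq\lim_{l\to\infty}\|Pu_l\|_{2,-1/16}=\|h\|_{2,-1/16}\leq4^{-\sigma-\gamma},
\]
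a contradiction.
\end{proof}

The following is the main estimate of the paper.

\begin{prop}\label{drift}
Set $b_i^j:=b(U_i^j)$. There are $q_i^j\in G$ with $q_i^j=\mathrm{id}+o(1)$ such that
\[
\lim_{i\to\infty}\sum_{j=0}^{N_i-1}\left|b_i^{j+1}-q_i^j\cdot b_i^j\right|=0.
\]
\end{prop}

\begin{proof}
Fix a large $i$ and $j<N_i$. Write $U:=U_i^j$, $U':=U_i^{j+1}$, $T:=T_i^j$, $m:=m(U)$ and $\epsilon:=2^{-j}\epsilon_i$. Let $e\in E_\lambda$ and $e'\in E_\mu$ be unit vectors with $\sigma:=\lambda+\mu\leq\Lambda$. Decompose
\[
UTe\cdot UTe'=Uz+u,\qquad z\in E_{\leq\sigma},\quad u\perp U(E_{\leq\sigma}).
\]
We first estimate $z$ and $u$. Since $T=D+o(1)$ is triangular, $Te$ is the sum of $T_\lambda e=4^\lambda e+o(1)$ and components of lower degree and size $o(1)$. The same holds for $Te'$. Expand the product accordingly. Each term other than $UT_\lambda e\cdot UT_\mu e'$ has total degree $\sigma'<\sigma$, and by the definition of $m$, its distance from $U(E_{\leq\sigma'})$ is $o(1)m$. Therefore
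\begin{equation}\label{remainder}
\|u\|_{2,-1}\leq(4^\sigma+o(1))m,\qquad\mathrm{pr}_\sigma z=b(U)(T_\lambda e,T_\mu e')+O(m).
\end{equation}
Also, $|z|\leq C$ and $\|\db u\|_{2,-1}\leq C\epsilon$, by Proposition \ref{frames}$(i)$ and H\"older's inequality. Lemma \ref{decay} now gives
\begin{equation}\label{Pu}
\|Pu\|_{2,-1/16}\leq(4^{-\gamma/2}+o(1))m+C\epsilon.
\end{equation}

Next, we compute in $L^2(\nu_{-1/16})$. We use Proposition \ref{frames}$(iii)$ in the first and last lines, and Lemma \ref{heat}$(iv)$ in the second:
\begin{align}
U'e\cdot U'e'&=PUTe\cdot PUTe'+O(\epsilon)\nonumber\\
&=PUz+Pu+O(\epsilon)\nonumber\\
&=U'T^{-1}z+Pu+O(\epsilon).\label{product}
\end{align}
Since $T^{-1}z\in E_{\leq\sigma}$, equations \eqref{Pu} and \eqref{product} show that for large $i$,
\[
m(U_i^{j+1})\leq4^{-\gamma/4}m(U_i^j)+C2^{-j}\epsilon_i.
\]
Summing over $j$, we obtain
\begin{equation}\label{summable}
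\sum_{j=0}^{N_i}m(U_i^j)\leq C\left(m(U_i^0)+\epsilon_i\right)\to0.
\end{equation}

Finally, apply $\mathrm{pr}_\sigma(U')^{\ast}$ to \eqref{product}. Since $T$ is triangular, $\mathrm{pr}_\sigma T^{-1}z=T_\sigma^{-1}\mathrm{pr}_\sigma z$. So \eqref{remainder} and \eqref{Pu} give
\[
b(U')(e,e')=T_\sigma^{-1}b(U)(T_\lambda e,T_\mu e')+O(m+\epsilon).
\]
Define $q_i^j$ to act on $E_\lambda$ by $4^\lambda T_\lambda^{-1}$, so that $q_i^j=\mathrm{id}+o(1)$. The powers of $4$ cancel because $\sigma=\lambda+\mu$, and hence $b(U')=q_i^j\cdot b(U)+O(m+\epsilon)$. The proposition follows from \eqref{summable}.
\end{proof}

\section{Uniqueness of the Limit Cone}

In this section, we combine Proposition \ref{drift} with the slice argument of \cite{DS}. We first record what the points $b(U)$ tell us about the cones.

\begin{lem}\label{tables}
Let $U$ and $\widetilde{U}$ be graded holomorphic frames on limit cones $Z$ and $\widetilde{Z}$. The stabilizer of $b(U)$ in $G$ is reductive. If $b(\widetilde{U})\in G\cdot b(U)$, then $Z$ and $\widetilde{Z}$ are holomorphically isometric, and $b(\widetilde{U})\in K\cdot b(U)$.
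\end{lem}

\begin{proof}
Both rings have generators and relations in degrees at most $\Lambda$. So a graded linear isomorphism between their parts of degree at most $\Lambda$, which respects all products of total degree at most $\Lambda$, extends uniquely to an isomorphism of graded algebras. Thus the stabilizer of $b(U)$ is the graded automorphism group of $\cA(Z)$, and $b(\widetilde{U})\in G\cdot b(U)$ implies $\cA(\widetilde{Z})\cong\cA(Z)$. Now apply Theorem \ref{algebra}$(ii),(iii)$. A holomorphic isometry preserving the vertices preserves the grading and the measure $\nu_{-1}$, which gives the last claim.
\end{proof}

The next lemma is an elementary local form of Luna's slice theorem \cite{Lun}. We need the smoothness of the invariants it provides, in order to absorb the errors in Proposition \ref{drift}.

\begin{lem}\label{slice}
Suppose $b_\ast\in B$ has reductive stabilizer $H\subseteq G$. Then there are a $K$-invariant neighborhood $\mathcal{U}$ of $K\cdot b_\ast$, a neighborhood $\mathcal{V}$ of the identity in $G$, and a smooth $K$-invariant map $\pi:\mathcal{U}\to\bC^N$ such that:

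$(i)$ $\pi(q\cdot b)=\pi(b)$ whenever $q\in\mathcal{V}$ and $b,q\cdot b\in\mathcal{U}$,

$(ii)$ $\pi(b_\ast)=0$, and $\pi(b)=0$ implies $b_\ast\in\overline{G\cdot b}$.
\end{lem}

\begin{proof}
Choose $H$-invariant complements $\mathfrak{m}$ of $\mathrm{Lie}(H)$ in $\mathrm{Lie}(G)$, and $S$ of $T_{b_\ast}(G\cdot b_\ast)$ in $B$. The map $(X,s)\mapsto e^X\cdot(b_\ast+s)$ is a diffeomorphism from a neighborhood of $0$ in $\mathfrak{m}\times S$ onto a neighborhood of $b_\ast$. Let $p=(p_1,\dots,p_N)$ be homogeneous generators of positive degree for the algebra $\bC[S]^H$. Near $b_\ast$, define
\[
\pi\left(e^X\cdot(b_\ast+s)\right):=p(s).
\]

If $q$ is close to the compact group $K\cap H$ and $X\in\mathfrak{m}$ is small, then $qe^X=e^{X'}h$, where $X'\in\mathfrak{m}$ is small and $h\in H$ is close to $K\cap H$. Then $qe^X\cdot(b_\ast+s)=e^{X'}\cdot(b_\ast+hs)$. So there are neighborhoods $\mathcal{W}$ of $K\cap H$ in $G$ and $\mathcal{O}$ of $b_\ast$ in $B$ such that $\pi(q\cdot b)=\pi(b)$ for $q\in\mathcal{W}$ and $b\in\mathcal{O}$.

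By compactness of $K$, we can shrink $\mathcal{O}$ and choose $\mathcal{V}$ so that any element of $K\mathcal{V}K$ taking a point of $\mathcal{O}$ into $\mathcal{O}$ lies in $\mathcal{W}$. Then $\pi|_{\mathcal{O}}$ extends to a $K$-invariant map on $\mathcal{U}:=K\cdot\mathcal{O}$ which satisfies $(i)$. Finally, since $H$ is reductive, $p(s)=0$ implies $0\in\overline{H\cdot s}$. This gives $(ii)$.
\end{proof}

\begin{prop}\label{ends}
Suppose that, in a static chain, $(i,0)$ converges to $Z'$ and $(i,N_i)$ converges to $Z''$. Then $Z'$ and $Z''$ are holomorphically isometric.
\end{prop}

\begin{proof}
Pass to a subsequence so that the results of Sections 4 and 5 hold. Let $\mathcal{K}\subseteq B$ be the set of limits of sequences $b_{i_l}^{j_l}$ with $i_l\to\infty$. By Proposition \ref{frames}$(ii)$ and Lemma \ref{framelimit}, each point of $\mathcal{K}$ has the form $b(U)$ for a graded holomorphic frame $U$ on a limit cone. We can also assume $b_i^0\to b'$ and $b_i^{N_i}\to b''$, where $b'$ and $b''$ come from frames on $Z'$ and $Z''$. By Lemma \ref{tables}, it suffices to show that $K\cdot b'=K\cdot b''$.

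Suppose not. Choose $b_\ast\in\mathcal{K}$ whose $G$-orbit has maximal dimension, and write $b_\ast=\lim_lb_{i_l}^{j_l}$. Its stabilizer is reductive by Lemma \ref{tables}, so Lemma \ref{slice} applies. Let $\delta(b)$ be the distance from $b$ to $K\cdot b_\ast$. Choose $\rho>0$ so small that $\{\delta\leq2\rho\}\subseteq\mathcal{U}$ and $\rho<\max\{\delta(b'),\delta(b'')\}$. Let $L$ be a bound for $|d\pi|$ on the compact set $\{\delta\leq2\rho\}$.

Starting from $j_l$, move toward the end of the chain at which $\delta$ has the larger limit. Let $j_l'$ be the first index reached at which $\delta(b_{i_l}^{j})\geq\rho$. The points $b_i^j$ are bounded, so Proposition \ref{drift} gives $|b_i^{j+1}-b_i^j|=o(1)$. After passing to a subsequence, we therefore have
\[
b_{i_l}^{j_l'}\to\widehat{b}\in\mathcal{K},\qquad\delta(\widehat{b})=\rho.
\]
Suppose $l$ is large, and $j,j+1$ both lie between $j_l$ and $j_l'$. Then $q_{i_l}^j\in\mathcal{V}$, and the set $\{\delta\leq2\rho\}$ contains both $b_{i_l}^j$ and the segment from $q_{i_l}^j\cdot b_{i_l}^j$ to $b_{i_l}^{j+1}$. By Lemma \ref{slice}$(i)$,
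\[
\left|\pi(b_{i_l}^{j+1})-\pi(b_{i_l}^j)\right|=\left|\pi(b_{i_l}^{j+1})-\pi(q_{i_l}^j\cdot b_{i_l}^j)\right|\leq L\left|b_{i_l}^{j+1}-q_{i_l}^j\cdot b_{i_l}^j\right|.
\]
Summing over $j$ and using Proposition \ref{drift}, we obtain $\pi(\widehat{b})=\pi(b_\ast)=0$. Hence $b_\ast\in\overline{G\cdot\widehat{b}}$.

The boundary of an orbit of an algebraic group consists of orbits of smaller dimension. So the choice of $b_\ast$ forces $b_\ast\in G\cdot\widehat{b}$. Lemma \ref{tables} then gives $\widehat{b}\in K\cdot b_\ast$, which contradicts $\delta(\widehat{b})=\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Suppose the theorem fails for some $\epsilon$ and $Y$, and take counterexamples with $\delta_i\to0$. After rescaling and translating in time, we can assume $t_0=0$ and $r_2=1$. By Theorem \ref{limits}, a subsequence converges to a cone $Z'$.

Since the conclusion fails for $Z'$, there are scales $s_i\in[r_{1,i},1]$ at which the rescaled flows have $\bF$-distance at least $\epsilon$ from the static flow on $Z'$. Define $N_i$ by $4^{-N_i-1}<s_i\leq4^{-N_i}$. The hypotheses, the monotonicity of the Nash entropy and Theorem \ref{limits} show that these data form a static chain. Pass to a subsequence so that $4^{N_i}s_i$ converges and $(i,N_i)$ converges to a cone $Z''$.

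By Theorem \ref{limits}$(v)$, the flows rescaled at scale $s_i$ converge to the static flow on $Z''$. By Proposition \ref{ends}, this is isometric to the static flow on $Z'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Consider two tangent flows at $y$, obtained along scales $r_p'\to0$ and $r_p''\to0$. Tangent flows are invariant under parabolic rescaling. So after passing to subsequences and changing $r_p''$ by a bounded factor, we can assume $r_p''=4^{-N_p}r_p'$ for integers $N_p\geq0$.

By \cite[Theorems 6.40 and 6.45]{Bam2}, there are points $(y_i,t_i)$ such that the flows $M_i$ based at $(y_i,t_i)$ $\bF$-converge to $\cX$ based at $y$. Their Nash entropies at a fixed scale are bounded below, by \cite[Theorem 15.45]{Bam3}.

For each $p$, choose $i(p)$ so large that, at each of the scales $4^{-j}r_p'$ with $0\leq j\leq N_p$, the rescalings of $M_{i(p)}$ and of $\cX$ have $\bF$-distance less than $1/p$ over $[-p,0]$. Rescale $M_{i(p)}$ at $(y_{i(p)},t_{i(p)})$ by $1/r_p'$. Every subsequential limit of the resulting flows $(p,j)$ is a tangent flow at $y$, and so is a Ricci-flat soliton. We have therefore obtained a static chain.

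Its two ends converge to the two given tangent flows. If $i(p)$ is large enough, this convergence includes their complex structures, as we see by composing the embeddings which realize smooth convergence. The first claim now follows from Proposition \ref{ends} and Theorem \ref{limits}$(v)$.

For tangent flows at infinity, use the basepoints $(x_i,0)$ and scales $r_p'\geq r_p''\to\infty$. The entropy bound at scale $r_p'$ follows from $\inf_\tau\cN_{x_\infty}(\tau)>-\infty$ and \cite[Theorem 15.45]{Bam3}. The rest of the argument is unchanged.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
$(i)$ Let $y\in\cX_{<0}$. The scalar curvature of any tangent flow at $y$ is nonpositive by hypothesis, and it is nonnegative because the tangent flow is ancient. Since $\square R=2|Rc|^2$, the tangent flow is Ricci-flat. So $y$ is a static point, and Theorem \ref{main1} applies.

$(ii)$ The metrics $(1-2\mu_it)g_i$, $t\in[-\frac14,0]$, are K\"ahler-Ricci flows. At points within bounded distance of $p_i$, their Nash entropy is bounded below, by \eqref{volume}, volume comparison and \cite[Theorem 8.1]{Bam1}.

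Consider two tangent cones at $x\in X$, obtained along scales $r_p'\to0$ and $r_p''=4^{-N_p}r_p'$. Choose $i(p)$ and $x_p\in M_{i(p)}$ so that, at each of the scales $4^{-j}r_p'$ with $0\leq j\leq N_p$, the rescalings of $(M_{i(p)},x_p)$ and $(X,x)$ are $1/p$-close in the pointed Gromov-Hausdorff sense.

Along any sequence $(p,j)$ with $p\to\infty$, the rescaled Ricci curvature tends to zero, and the rescaled manifolds subconverge to a tangent cone at $x$. Their heat kernels converge to that of the cone, which is Gaussian when based at the vertex \cite{Din}. So the rescaled flows converge to the Ricci-flat soliton on that tangent cone. We again have a static chain, and Proposition \ref{ends} shows that the two tangent cones are isometric.
\end{proof}

\begin{thebibliography}{Bam3}

\bibitem[Bam1]{Bam1} R. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

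\bibitem[Bam2]{Bam2} R. Bamler, \emph{Compactness theory of the space of super Ricci flows}, Invent. Math. 233 (2023).

\bibitem[Bam3]{Bam3} R. Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.

\bibitem[CC]{CC} J. Cheeger and T. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997).

\bibitem[CSW]{CSW} X. Chen, S. Sun and B. Wang, \emph{K\"ahler-Ricci flow, K\"ahler-Einstein metric, and K-stability}, Geom. Topol. 22 (2018).

\bibitem[CM]{CM} T. Colding and W. Minicozzi, \emph{On uniqueness of tangent cones for Einstein manifolds}, Invent. Math. 196 (2014).

\bibitem[CN]{CN} T. Colding and A. Naber, \emph{Characterization of tangent cones of noncollapsed limits with lower Ricci curvature bounds and applications}, Geom. Funct. Anal. 23 (2013).

\bibitem[CS]{CS} T. Collins and G. Sz\'ekelyhidi, \emph{K-semistability for irregular Sasakian manifolds}, J. Differential Geom. 109 (2018).

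\bibitem[Dem]{Dem} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\db$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

\bibitem[Din]{Din} Y. Ding, \emph{Heat kernels and Green's functions on limit spaces}, Comm. Anal. Geom. 10 (2002).

\bibitem[DS]{DS} S. Donaldson and S. Sun, \emph{Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry, II}, J. Differential Geom. 107 (2017).

\bibitem[FL]{FL} H. Fang and Y. Li, \emph{Strong uniqueness of tangent flows at cylindrical singularities in Ricci flow}, preprint (2025).

\bibitem[Hal]{Hal} M. Hallgren, \emph{K\"ahler-Ricci tangent flows are infinitesimally algebraic}, arXiv:2312.06577.

\bibitem[HJ]{HJ} M. Hallgren and W. Jian, \emph{Tangent flows of K\"ahler metric flows}, J. Reine Angew. Math. 805 (2023).

\bibitem[HZ]{HZ} M. Hallgren and J. Zhang, \emph{Singular K\"ahler-Ricci shrinkers and polarized Fano fibrations}, arXiv:2605.25213.

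\bibitem[HS]{HS} H.-J. Hein and S. Sun, \emph{Calabi-Yau manifolds with isolated conical singularities}, Publ. Math. IH\'ES 126 (2017).

\bibitem[JS1]{JS1} W. Jian and J. Song, \emph{Type I estimates for the K\"ahler-Ricci flow I}, arXiv:2609.39620.

\bibitem[JS2]{JS2} W. Jian and J. Song, \emph{Type I estimates for the K\"ahler-Ricci flow II}, arXiv:2610.22941.

\bibitem[Li]{Li} C. Li, \emph{Notes on weighted K\"ahler-Ricci solitons and application to Ricci-flat K\"ahler cone metrics}, arXiv:2107.02088.

\bibitem[LWX]{LWX} C. Li, X. Wang and C. Xu, \emph{Algebraicity of the metric tangent cones and equivariant K-stability}, J. Amer. Math. Soc. 34 (2021).

\bibitem[LX]{LX} C. Li and C. Xu, \emph{Stability of valuations: higher rational rank}, Peking Math. J. 1 (2018).

\bibitem[LS]{LS} G. Liu and G. Sz\'ekelyhidi, \emph{Gromov-Hausdorff limits of K\"ahler manifolds with Ricci curvature bounded below II}, Comm. Pure Appl. Math. 74 (2021).

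\bibitem[Lun]{Lun} D. Luna, \emph{Slices \'etales}, Bull. Soc. Math. France, M\'emoire 33 (1973).

\bibitem[Sun]{Sun} S. Sun, \emph{Bubbling of K\"ahler-Einstein metrics}, arXiv:2303.11309.

\bibitem[SZ]{SZ} S. Sun and J. Zhang, \emph{K\"ahler-Ricci shrinkers and Fano fibrations}, arXiv:2410.09661.

\bibitem[XZ]{XZ} C. Xu and Z. Zhuang, \emph{Boundedness of log Fano cone singularities and discreteness of local volumes}, arXiv:2404.17134.

\end{thebibliography}
\end{document}
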